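# Limit multiplicities for principal congruence subgroups of every reductive group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any connected reductive group over a number field. We prove that the discrete and the cuspidal spectrum of its principal congruence subgroups converge to the Plancherel measure, with a power saving for traces. This was previously known only under the conjectural property (TWN) of global intertwining operators.

## 1. Introduction

Let $G$ be a connected reductive group over a number field $F$, and let $S$ be a finite set of places containing the archimedean ones. Put $[G]=G(F)\backslash G(\mathbb A)^1$. Let $\mathsf R$ be the regular representation on $L^2([G])$, with discrete part $\mathsf R_{\rm disc}$ and cuspidal part $\mathsf R_{\rm cusp}$. For an ideal $\mathfrak n$ prime to $S$, of norm $N$, let $K^S(\mathfrak n)\subset G(\mathbb A^S)$ be the principal congruence subgroup. On the unitary dual of $G(F_S)^1$ define
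$$\mu_{\mathfrak n}=\frac{\operatorname{vol}K^S(\mathfrak n)}{\operatorname{vol}[G]}\sum_\pi\dim\operatorname{Hom}\big(\pi,L^2([G])^{K^S(\mathfrak n)}\big)\,\delta_\pi .$$
The *limit multiplicity property* asserts that, as $N\to\infty$:

1. $\mu_{\mathfrak n}(A)\to\mu_{\rm pl}(A)$ for every bounded Jordan measurable subset $A$ of the tempered dual;
2. $\mu_{\mathfrak n}(A)\to0$ for every bounded set $A$ of nontempered representations.

### Previous results

For compact quotients the property is due to DeGeorge–Wallach [DW], Delorme [De] and Sauvageot [Sau]. For noncompact quotients, Savin [Sav] treated a single representation, Deitmar–Hoffmann [DH] obtained partial results in $\mathbb Q$-rank one, and Shin [Sh] treated forms with discrete series at infinity.

Finis, Lapid and Müller [FLM15] proved the full property for $\mathrm{GL}(n)$ and $\mathrm{SL}(n)$. They reduced the general case to two conjectures on intertwining operators: a local degree bound (BD), and a bound (TWN) on the winding numbers of the global normalizing factors. Finis and Lapid [FL18] extended this reduction to general congruence subgroups.

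Property (BD) was proved at almost all places in [FL19], and recently at all places by Glazer, Lapid, Mao and Shusterman [GLMS]. The best previous result is therefore limit multiplicity for groups satisfying (TWN). That property was proved in [FL17], using functoriality, for inner forms of $\mathrm{GL}(n)$ and $\mathrm{SL}(n)$, quasi-split classical groups and their similitude groups, and $G_2$. It is open in general.

### The new result

Let $\mathcal H(G(F_S)^1)$ be the algebra of smooth, compactly supported, bi-$K_S$-finite functions.

**Theorem 1.** *For every connected reductive $G/F$ there is $\delta>0$ such that, for all $S$, all $h\in\mathcal H(G(F_S)^1)$ and all $\mathfrak n$ prime to $S$,*
$$\operatorname{tr}\mathsf R_\bullet\big(h\otimes\mathbf 1_{K^S(\mathfrak n)}\big)=\operatorname{vol}[G]\,h(1)+O_h(N^{-\delta}),\qquad\bullet\in\{\mathrm{disc},\mathrm{cusp}\}.$$

Sauvageot's density principle says that convergence of these traces for all $h$ implies the limit multiplicity property ([Sau], completed in [Ta]; see [FLM15, §2]). Hence:

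**Corollary 2.** *The principal congruence subgroups of every connected reductive group over a number field have the limit multiplicity property. The same holds when only cusp forms are counted.*

This includes the groups of type $F_4,E_6,E_7,E_8$ and the classical groups that are not quasi-split. No case of functoriality is used. We do not prove (TWN) itself, and we do not treat arbitrary congruence subgroups.

### Method

Our weighting resembles that of Wong [Wo]. There one inserts at the unramified places test functions built from local $L$-factors, so that the spectral side is weighted by them, and one does not first remove the nontempered spectrum. No theorem of [Wo] is used here.

We weight by *reciprocal* local $L$-factors. Every noncuspidal representation determines a Hecke character $\chi$ for which a $\chi$-twisted local $L$-factor has a pole at each split unramified place. The reciprocal factors thus give a sieve that majorizes the noncuspidal spectrum. Hecke operators were used to discard Eisenstein series at fixed level by Lindenstrauss–Venkatesh [LV] and, with many primes, by Finis–Lapid [FL21].

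In the level aspect there are too many characters $\chi$ for a union bound. The new observation (Lemma 3) is that a typical type at the ramified places is compatible with very few of them. This gives the lower bound in Theorem 1.

For the upper bound we do not estimate winding numbers individually. We show that they are positive up to a small distribution, using the Maass–Selberg relations and Euler products in their region of absolute convergence. The factorization involved is modelled on Selberg's treatment of the scattering determinant. An induction on Levi subgroups, modelled on [FLM15], then finishes the proof.

## 2. Conventions

As in [FLM15], fix a minimal Levi subgroup $M_0$ and a maximal compact subgroup $K=\prod K_v$ admissible for $M_0$. Fix a lattice in a faithful representation whose stabilizer is $K_{\rm fin}$. It defines the groups $K(\mathfrak n)$. For finite $v$, give $K_v$ volume 1. Representations of $G(\mathbb A)^1$ are viewed as representations of $G(\mathbb A)=G(\mathbb A)^1\times A_G$ trivial on $A_G$, and likewise for Levi subgroups.

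The letters $c,C$ denote positive constants independent of $\mathfrak n$, and $\varepsilon>0$ is arbitrary. We write $\|f\|_k$ for the sum of the $L^1$-norms of the derivatives of $f$ of order at most $k$.

If $H$ is $G$, a Levi subgroup, a parabolic subgroup or its unipotent radical, then
$$N^{\dim H-\varepsilon}\ll[K_{\rm fin}\cap H:K(\mathfrak n)\cap H]\ll N^{\dim H+\varepsilon}.\tag{1}$$
This follows from Hensel's lemma and point counts at almost all places, the exponential map at the others, and the bound $C^{\#\{v\mid\mathfrak n\}}\ll N^\varepsilon$.

By the Dixmier–Malliavin theorem and polarization, it suffices to prove Theorem 1 for $h=u*u^*$. Then $\operatorname{tr}\mathsf R_{\rm cusp}\le\operatorname{tr}\mathsf R_{\rm disc}$ on our test functions, so it suffices to prove, for large $N$,
$$\operatorname{tr}\mathsf R_{\rm cusp}(h\otimes\mathbf 1_{K^S(\mathfrak n)})\ge\operatorname{vol}[G]\,h(1)-O_h(N^{-\delta}),\tag{A}$$
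$$\operatorname{tr}\mathsf R_{\rm disc}(h\otimes\mathbf 1_{K^S(\mathfrak n)})\le\operatorname{vol}[G]\,h(1)+O_h(N^{-\delta}).\tag{B}$$

## 3. The lower bound

Put $d=[F:\mathbb Q]$ and $Y=N^a$, where $a>0$ is a small constant chosen at the end. Implied constants may depend on $h$ and $a$, but the exponents $c,C$ do not.

For each proper standard parabolic subgroup $P=MU$, fix a nontrivial $F$-cocharacter $\eta=\eta_P$ of $Z(M)\cap G_{\rm der}$. By admissibility, $\eta(\mathcal O_v^\times)\subset K_v$. An irreducible automorphic representation $\sigma$ of $M(\mathbb A)$, not necessarily unitary, has a central character $\omega_\sigma$. It gives a quasi-character $\chi_\sigma=\omega_\sigma\circ\eta$ of $F^\times\backslash\mathbb A^\times$.

### 3.1. Two lemmas on finite groups

Let $\mathcal G=K^S/K^S(\mathfrak n)$. Let $\mathcal P$ and $\mathcal U$ be the images of $K^S\cap P$ and $K^S\cap U$. For an irreducible representation $\rho$ of $\mathcal G$, of dimension $d_\rho$, let $\Xi_P(\rho)$ be the set of characters of $\prod_{v\notin S}\mathcal O_v^\times$ that occur, through $\eta$, in $\rho^{\mathcal U}$.

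**Lemma 3.** *If $\rho$ occurs in $\operatorname{Ind}_P^G\sigma$, then the restriction of $\chi_\sigma$ lies in $\Xi_P(\rho)$. Moreover,*
$$\sum_\rho d_\rho^2\,|\Xi_P(\rho)|\ll N^\varepsilon|\mathcal G|.$$

*Proof.* The first claim is Frobenius reciprocity.

For $\psi\in\Xi_P(\rho)$, the $\psi$-eigenspace in $\rho^{\mathcal U}$ is stable under $\mathcal P$, because $\eta$ is central in $M$. Its translates span $\rho$, so its dimension is at least $d_\rho/[\mathcal G:\mathcal P]$. Hence $d_\rho|\Xi_P(\rho)|\le[\mathcal G:\mathcal P]\dim\rho^{\mathcal U}$.

Since $\sum_\rho d_\rho\dim\rho^{\mathcal U}=[\mathcal G:\mathcal U]$, the sum in the lemma is at most $|\mathcal G|\,[\mathcal G:\mathcal P]/|\mathcal U|$. Now apply (1) and $\dim G/P=\dim U$. ∎

Fix an $F$-basis of $\operatorname{Lie}G$, and let $|\cdot|_v$ be the maximum norm on matrices.

**Lemma 4.** *For $k\in\prod_{v\mid\mathfrak n}K_v$,*
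$$\sum_\rho d_\rho|\operatorname{tr}\rho(k)|\ll|\mathcal G|\,N^{-1/6+\varepsilon}\prod_{v\mid\mathfrak n}|\operatorname{Ad}k_v-1|_v^{-1/2}.$$

*Proof.* By Cauchy–Schwarz and orthogonality, the left side is at most $|\mathcal G|\,|k^{\mathcal G}|^{-1/2}$, where $k^{\mathcal G}$ is the conjugacy class. Write $n=v(\mathfrak n)$, $q=q_v$ and $|\operatorname{Ad}k_v-1|_v=q^{-j}$. It suffices to show that the class of $k_v$ in $K_v/K_v(\mathfrak p^n)$ has at least $cq^{n/3-j}$ elements.

First let $v$ lie outside a suitable fixed finite set.

* If $n\ge2$, the subgroup $K_v(\mathfrak p^{\lceil n/2\rceil})/K_v(\mathfrak p^n)$ is equivariantly isomorphic to the Lie algebra over $\mathcal O_v/\mathfrak p^{\lfloor n/2\rfloor}$. The image of $\operatorname{Ad}k_v-1$ on it has at least $q^{\lfloor n/2\rfloor-j}\ge q^{n/3-j}$ elements, and hence so does the class.
* If $n=1$, we may assume $j=0$. The centralizer of the reduction of $k_v$ is then a proper subvariety of bounded degree. It has $O(q^{\dim G-1})$ points, so the class has $\gg q$ elements.

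At the finitely many remaining places, the first argument applies through the exponential map, with $\lceil n/2\rceil+O(1)$ in place of $\lceil n/2\rceil$. ∎

### 3.2. The weight

Fix a maximal $F$-torus $T\subset M_0$, with absolute Weyl group $W$. Let $\mathcal Q$ be the set of places $v\notin S$ with $v\nmid\mathfrak n$ and $q_v\le Y^{d+4}$, at which $T$ splits and $K_v$ is hyperspecial in the apartment of $T$. Chebotarev's theorem gives $|\mathcal Q|\gg Y^{d+4}/\log Y$. Let $\|\cdot\|$ be the usual height on $G(\mathbb A)$, and put $\square=[0,1]+i[0,1]$.

**Lemma 5.** *For each $P$ and each quasi-character $\chi$ of $F^\times\backslash\mathbb A^\times$ unramified on $\mathcal Q$, there is a positive element $B=B_{P,\chi}$ of the spherical Hecke algebra of $G(F_{\mathcal Q})$ with the following properties.*

1. *$|B(g)|\le B(1)\ll Y^{-d-3}$ for all $g$.*
2. *$B$ is supported on elements of $\prod_{v\in\mathcal Q}K_vG_{\rm der}(F_v)$ of height $\ll Y^C$.*
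3. *If $\chi_\sigma=\chi|\cdot|^s$ for some $s\in\square$, then $B$ acts by a scalar $\ge1$ on the $K_{\mathcal Q}$-fixed vectors of every irreducible unitary subquotient of $\operatorname{Ind}_P^G\sigma$.*

Here "positive" means a sum or integral of elements $A^**A$.

*Proof.* Identify spherical Hecke functions at $v\in\mathcal Q$ with their Satake transforms. These are functions of an unramified character $\xi$ of $T(F_v)$. Write $\xi^\nu=\xi(\nu(\varpi_v))$. For $z\in\mathbb C^\times$ set
$$D_z(\xi)=\prod_{\nu\in W\eta}\frac{(\xi^\nu-z)(\xi^{-\nu}-\bar z)}{1+|z|^2}.$$
For unitary $\xi$ this is a multiple of $|L_v|^{-2}$, where $L_v=\prod_\nu(1-z^{-1}\xi^\nu)^{-1}$ is the twisted $L$-factor of the virtual representation with weights $W\eta$.

On unitary $\xi$ the function $D_z$ is nonnegative and not identically zero, and it extends continuously to $z\in\mathbb P^1(\mathbb C)$. By Macdonald's formula, the spherical Plancherel measure at $v$ dominates a fixed multiple of the Sato–Tate measure. By compactness, the Plancherel mean $m_v(z)$ of $D_z$ is therefore at least some $c>0$.

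Put $a_{v,z}=1-D_z/m_v(z)$. Its mean is zero, so as a Hecke function it vanishes on $K_v$. Its Laurent coefficients are uniformly bounded, as are their derivatives of order at most 2 in the real and imaginary parts of $\log z$. Define
$$A_s=\frac1{|\mathcal Q|}\sum_{v\in\mathcal Q}a_{v,\,\chi(\varpi_v)q_v^{-s}},\qquad B=4\sum_{\partial}\int_\square(\partial A_s)^**(\partial A_s)\,dx\,dy,$$
where $s=x+iy$ and $\partial$ runs over $1,\partial_x,\partial_y,\partial_x\partial_y$.

The summands of $\partial A_s$ have disjoint supports. The Plancherel formula thus gives $\|\partial A_s\|_2^2\ll(\log Y)^4/|\mathcal Q|$, which proves (1). The exponents in $D_z$ lie in a fixed finite set of cocharacters of $T\cap G_{\rm der}$, which proves (2).

In (3), the Satake parameter at $v$ has a representative with $\xi^\eta=\chi(\varpi_v)q_v^{-s}$. So $A_s$ acts by exactly 1 at this $s$, whether or not the representation is tempered. Apply the elementary inequality $\sup_\square|\phi|^2\le4\sum_\partial\int_\square|\partial\phi|^2$ to the eigenvalue $\phi(s)$ of $A_s$. ∎

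### 3.3. Proof of (A)

Let $e_\rho=d_\rho\overline{\operatorname{tr}\rho}$ on $\prod_{v\mid\mathfrak n}K_v$. Components of a test function that are not displayed are $\mathbf 1_{K_v}$. Put
$$f=\sum_\rho h\otimes e_\rho=|\mathcal G|\;h\otimes\mathbf 1_{K^S(\mathfrak n)}.$$

Let $z_1,\dots,z_l$ generate the centre of the enveloping algebra of $G(F_\infty)^1$, and put $\mathfrak z=1+\sum z_i^*z_i$. It acts on an irreducible unitary representation $\Pi$ by a scalar $\mathfrak z(\Pi)\ge1$. The infinitesimal character of $\Pi$ has norm $O(\mathfrak z(\Pi))$.

Call $\rho$ *good* if $|\Xi_P(\rho)|\le Y$ for all $P$, and *bad* otherwise. Let $\rho$ be good, and let $\Pi$ be an irreducible unitary subquotient of $\operatorname{Ind}_P^G\sigma$ with $\Pi(h\otimes e_\rho)\ne0$ and $\mathfrak z(\Pi)\le Y$. Then:

* the restriction of $\chi_\sigma$ to $\prod_{v\notin S}\mathcal O_v^\times$ lies in $\Xi_P(\rho)$;
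* its conductor at the finite places of $S$ is bounded in terms of $h$;
* its differential at infinity is $O(Y)$.

The group $F^\times\backslash\mathbb A^\times/\prod_{v<\infty}\mathcal O_v^\times$ is the product of $\mathbb R$ and a compact Lie group of dimension $d-1$. So these $\chi_\sigma$ lie in $O(Y\cdot Y^{d-1}\cdot Y^2)$ squares $\{\chi|\cdot|^s:s\in\square\}$, with $\chi$ unramified on $\mathcal Q$. Let $B_\rho$ be the sum of the corresponding $B_{P,\chi}$ over all $P$. Then $B_\rho(1)\ll Y^{-1}$.

Define a positive test function on $G(\mathbb A)^1$ by
$$\Phi=Y^{-1}\mathfrak zf+\sum_{\rho\ \rm bad}h\otimes e_\rho+\sum_{\rho\ \rm good}h\otimes e_\rho\otimes B_\rho .$$
By Lemma 3,
$$|\Phi(g)|\le\Phi(1)\ll|\mathcal G|\,N^\varepsilon Y^{-1}.\tag{2}$$

If $\Pi$ is an irreducible unitary subquotient of some $\operatorname{Ind}_P^G\sigma$ with $P\ne G$, then $\Pi(f)\le\Pi(\Phi)$. Indeed, when $\mathfrak z(\Pi)>Y$ the first term of $\Phi$ suffices. Otherwise the other two terms suffice, by Lemma 5(3).

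By Langlands' spectral decomposition, the orthogonal complement of the cusp forms is a direct integral of such $\Pi$. Extending $\mathsf R_{\rm cusp}(f)$ by zero, we obtain
$$\mathsf R(f)\le\mathsf R_{\rm cusp}(f)+\mathsf R(\Phi).$$

Let $\Omega\subset[G]$ be the image of $\{x:\|x\|\le Y\}$. It is compact, and reduction theory gives $\operatorname{vol}([G]\smallsetminus\Omega)\ll Y^{-c}$. Compress the last inequality to $L^2(\Omega)$ and take traces. Since $\mathsf R(f)$ and $\mathsf R(\Phi)$ are positive with continuous kernels,
$$\operatorname{tr}\mathsf R_{\rm cusp}(f)\ge\int_\Omega\sum_{\gamma\in G(F)}(f-\Phi)(x^{-1}\gamma x)\,dx.\tag{3}$$

*Central terms.* By Lemma 5(2), a central $\gamma$ that contributes lies in $\operatorname{supp}(h)\times K^S$, hence in a fixed finite set. For large $N$ only $\gamma=1$ contributes to $f$, and it gives $|\mathcal G|\operatorname{vol}(\Omega)h(1)$. The central terms of $\Phi$ are bounded by (2).

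*Noncentral terms.* Let $\|x\|\le Y$ and put $g=x^{-1}\gamma x$. A contributing $\gamma$ has height $\ll Y^C$, so there are $O(Y^C)$ of them. If $\gamma$ is not central, the product formula gives
$$1\le\prod_v|\operatorname{Ad}\gamma-1|_v\ll Y^C\prod_v|\operatorname{Ad}g_v-1|_v\ll Y^{C'}\prod_{v\mid\mathfrak n}|\operatorname{Ad}g_v-1|_v .$$
Hence, by Lemma 4,
$$|f(g)|+|\Phi(g)|\ll\sum_\rho|e_\rho((g_v)_{v\mid\mathfrak n})|\ll|\mathcal G|\,Y^CN^{-1/6+\varepsilon}.$$

Dividing (3) by $|\mathcal G|$ gives (A) with error $O(Y^{-c}+N^\varepsilon Y^{-1}+Y^CN^{-1/6+\varepsilon})$. This is a negative power of $N$ when $a$ and $\varepsilon$ are small. ∎

## 4. Winding numbers are essentially positive

In this section $\mathfrak n$ is any nonzero ideal and $\mathcal F$ is a fixed finite set of $K_\infty$-types. All Levi subgroups contain $M_0$. A Levi subgroup $M$ carries the level $K(\mathfrak n)\cap M$ and the set of types that occur in restrictions of members of $\mathcal F$.

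Call a representation $\pi$ in the discrete spectrum of $M$ *relevant* if it has a nonzero vector of this level and of these types. Let $\Lambda(\pi)$ be 2 plus the norm of its infinitesimal character. We work with a parameter $\Lambda\gg\Lambda(\pi)$, and $X$ denotes any quantity of the form $C\Lambda^C\log2N$.

For $P\in\mathcal P(M)$, let $I_\pi(P,\lambda)$ be the representation induced from the $\pi$-isotypic discrete spectrum. Let $V_\pi$ be its finite-dimensional subspace of level $K(\mathfrak n)$ and types $\mathcal F$. This subspace is zero unless $\pi$ is relevant.

### 4.1. Normalization

Let $P,Q\in\mathcal P(M)$ be adjacent along a reduced root $\alpha$ of $P$, in $G$ or in a Levi subgroup. The global intertwining operator $M_{Q|P}(\lambda)$ depends only on $s=\langle\lambda,\alpha^\vee\rangle$.

Let $S'$ consist of the archimedean places, the divisors of $\mathfrak n$, and a fixed finite set of bad places. We treat the archimedean places together as one place $\infty$, and put $n_v=v(\mathfrak n)$. On vectors unramified outside $S'$,
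$$M_{Q|P}(s)=c_\alpha(\pi,s)\bigotimes_{v\in S'}J_v(s),$$
with the identity acting on the multiplicity space. Here $J_v$ is the unnormalized local operator, and $c_\alpha$ is the Gindikin–Karpelevich Euler product outside $S'$. Unitary Satake parameters are $O(q_v^C)$, so $|c_\alpha(\pi,s)|\asymp1$ uniformly for $\operatorname{Re}s\ge C$.

We quote two local results.

**(L1)** ([GLMS]; see [FL19] for almost all $v$.) For finite $v$ and $m\ge1$, the matrix coefficients of $J_v(s)$ on $K_v(\mathfrak p^m)$-fixed vectors are rational functions of $z=e^{-\ell_vs}$ of degree $O(m)$, uniformly in $v$ and $\pi_v$. Here $\ell_v$ is a fixed positive rational multiple of $\log q_v$.

This is (BD). It is stated there for maximal parabolic subgroups over $F_v$, and $J_v$ is a product of boundedly many operators induced from that case.

The operator $J_v(it)^*J_v(it)$ is a scalar [Wa, IV.3]. By (L1) and the Fejér–Riesz lemma, this scalar equals $|r_v(it)|^2$ for a rational function $r_v$ of $z$ of degree $O(1+n_v)$. Put $R_v=r_v^{-1}J_v$.

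**(L2)** ([A89, §§2–3]; Lapid's appendix to [MS].) One has $J_\infty=r_\infty R_\infty$, where $r_\infty$ is a constant of size $\asymp1$ times $O(1)$ factors $\Gamma_{\mathbb R}(as+b)^{\pm1}$, with $0<a\asymp1$ and $b\ll\Lambda$. The operator $R_\infty$ is unitary on $i\mathbb R$. On the types in $\mathcal F$, its matrix coefficients are rational in $s$ of degree $O(1)$.

Set $n_\alpha(\pi,s)=c_\alpha(\pi,s)\prod_{v\in S'}r_v(s)$ and $R_{Q|P}=\bigotimes R_v$, so that $M_{Q|P}=n_\alpha R_{Q|P}$. The function $n_\alpha$ is meromorphic and has modulus 1 on $i\mathbb R$. The same $n_\alpha$ serves for all pairs adjacent along $\alpha$, since their operators are induced from a single rank one operator. Put
$$\theta_\alpha(\pi,t)=-\frac{n_\alpha'}{n_\alpha}(\pi,it)\in\mathbb R,\qquad\|\phi\|_*=\max_{j\le2}\,\sup_t\,(1+|t|)^4|\phi^{(j)}(t)|.$$
Call a function *tempered* if it is integrable against $(1+|t|)^{-k}$ for some $k$.

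**Proposition 6.** *Let $\pi$ be relevant and let $\Lambda=\Lambda(\pi)$.*

(a) *On $V_\pi$ one has $\int\|R_{Q|P}'(it)\|(1+|t|)^{-2}dt\ll X$.*

(b) *There is a decomposition $\theta_\alpha=\theta_\alpha^++\theta_\alpha^0$ into tempered functions such that $\theta_\alpha^+\ge0$ and $|\int\theta_\alpha^0\phi|\ll X\|\phi\|_*$ for all Schwartz functions $\phi$.*

### 4.2. Tame factors and the proof of (a)

Call a meromorphic function *tame* if it is a nonzero constant times a product of

* $O(X)$ factors $e^{\ell s}$, $(1-ue^{\ell s})^{\pm1}$ or $(s-u)^{\pm1}$, with $u\in\mathbb C$, $\ell\in\mathbb R$ and $\sum|\ell|\ll X$;
* $O(1)$ factors $\Gamma(as+b)^{\pm1}$, with $0<a\asymp1$ and $b\ll\Lambda$.

For example, $\prod_{v\in S'}r_v$ is tame. For tame $g$ and real $x\ll\Lambda$,
$$\int\Big|\operatorname{Re}\frac{g'}g(x+it)\Big|(1+|t|)^{-2}dt\ll X.\tag{4}$$
Indeed, $\operatorname{Re}g'/g$ is the $t$-derivative of $\arg g$. On a unit interval, the argument of a factor of the first kind varies by $O(1+|\ell|)$. For a Gamma factor, split off $O(\Lambda)$ linear factors and use Stirling's formula.

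A generic matrix coefficient of $R_v$ has all the poles of $R_v$, with their full orders. So $R_v$ has $O(1+n_v)$ poles in $z$, or $O(1)$ poles in $s$ if $v=\infty$. The same holds for $R_v(s)^{-1}=R_v(-\bar s)^*$.

Let $b_v$ be the finite Blaschke product that cancels these poles in $|z|<1$, or in $\operatorname{Re}s>0$ if $v=\infty$. By the maximum principle,
$$\|b_v(s)R_v(s)^{\pm1}\|\le1\qquad(\operatorname{Re}s\ge0).\tag{5}$$
The product $b=\prod b_v$ is tame and has $O(X)$ real zeros.

Write $R=R_{Q|P}$. The operator $R(it)^{-1}R'(it)$ is self-adjoint. By (5), $\|R(x+it)^{\pm1}\|\le1+x|b'(it)|+O(x^2)$ as $x\downarrow0$. Hence $\|R'(it)\|\le|b'(it)|=|\operatorname{Re}(b'/b)(it)|$, and (4) proves (a).

### 4.3. Cuspidal data

Let $\sigma$ be cuspidal on a maximal Levi subgroup of a reductive group $H$. Let $M(s)$ be the intertwining operator to the opposite parabolic subgroup, on the $\sigma$-isotypic cuspidal space. We use two standard consequences of the Maass–Selberg relations ([A80, §4], [MW, IV.3]). The constants $c_0,c_1$ depend only on $H$.

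**(M1)** For $x=\operatorname{Re}s\ge0$ and $t=\operatorname{Im}s\ne0$, one has $\|M(s)\|\le e^{c_0x}(1+2x/|t|)$.

To recall why, let $\varphi$ be a unit vector and put $y=e^{-c_0x}\|M(s)\varphi\|$. The squared norm of the truncated Eisenstein series is nonnegative, which gives $(1-y^2)/2x+y/|t|\ge0$. The truncation parameter depends only on $H$.

**(M2)** The poles of $M(s)$ in $\operatorname{Re}s\ge0$ are simple and lie in $(0,c_1]$. If there are any, then a nontrivial Weyl element $w$ fixes $\sigma$. The operator $M(w,s)$ is then self-adjoint for real $s$, and its residues at these poles are positive semidefinite. It differs from $M(s)$ by an exponential factor and a constant unitary operator.

**Lemma 7.** *Let $\sigma$ be cuspidal and relevant, with $\Lambda(\sigma)\ll\Lambda$. Let $n(s)=n_\beta(\sigma,s)$ for a reduced root $\beta$, and let $x\ll\Lambda$ be real. Then $-\operatorname{Re}(n'/n)(x+it)$ is the sum of a nonnegative function of $t$ and a function whose integral against any $\phi\in C_c^\infty(\mathbb R)$ is $O(X\|\phi\|_*)$.*

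*Proof.* Work in the Levi subgroup of relative rank one attached to $\beta$. Use cuspidal vectors of the given archimedean types and of level $\mathfrak p^{n_v+C}$ at each finite $v\in S'$. Define $R$ and $b$ on this space as in §4.2, and put
$$m(s)=e^{-c_0s}b(s)n(s).$$
Since $m\cdot\mathrm{Id}=e^{-c_0s}M\cdot bR^{-1}$, (M1) and (5) give
$$|m(s)|\le1+2\operatorname{Re}s/|\operatorname{Im}s|\qquad(\operatorname{Re}s\ge0).\tag{6}$$
The poles $s_1<\dots<s_k$ of $m$ in this half-plane are simple and lie in $(0,c_1]$. We have no useful bound for $k$.

*Step 1: a lower bound at one point.* For finite $v\in S'$, choose a subgroup $K'$ with Iwahori factorization between the levels $\mathfrak p^{n_v+C}$ and $\mathfrak p^{n_v}$. Let $\xi$ be a unit vector of $\sigma_v$ of level $\mathfrak p^{n_v}$. Let $\varphi$ be the $K'$-invariant section supported on $PK'$ with $\varphi(1)=\xi$. Then $(J_v(s)\varphi)(1)=\operatorname{vol}(\bar U\cap K')\,\xi$. So $\|J_v(s)\|\ge q_v^{-C(1+n_v)}$, and (5) gives
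$$|r_v(s)|\ge|b_v(s)|\,q_v^{-C(1+n_v)}.$$

Take $s_0=C\Lambda\ge2c_1$ with $C$ large. On $[s_0,s_0+1]$ the Euler product is $\asymp1$, and $\log|r_\infty|=O(\Lambda^2)$ by Stirling's formula.

Over this interval, the mean of $-\log|\cdot|$ of one Blaschke factor is $O(s_0\ell_v)$ at a finite place. To see this, note that $|e^{-\ell_vs}-u|\ge\ell_ve^{-\ell_v(s_0+1)}|s-s'|$, where $s'$ is the point of the interval with $e^{-\ell_vs'}$ nearest to $|u|$. At $\infty$ the mean is $O(s_0)$, because $|s+\bar u|\le|s-u|+2s$. So the mean of $-\log|b|$ is $O(X)$, and there is a point $s_*\in[s_0,s_0+1]$ with
$$\log|m(s_*)|\ge-O(X).\tag{7}$$

*Step 2: zeros separate the poles.* Let $\mathcal J$ be the set of $j<k$ for which $b$ has no zero in $[s_j,s_{j+1}]$. Then $k-|\mathcal J|\ll X$.

For $j\in\mathcal J$, the operator $R$ is holomorphic and invertible on $[s_j,s_{j+1}]$. The residues of $M(w,s)$ at the two endpoints are therefore invertible, and by (M2) they are positive definite. So the self-adjoint operator $M(w,s)$ is positive definite just to the right of $s_j$ and negative definite just to the left of $s_{j+1}$. It must be singular somewhere in between. As $R$ is invertible there, $m$ has a zero $s_j'\in(s_j,s_{j+1})$.

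*Step 3: factorization.* Write $\kappa_u(s)=(s-u)/(s+\bar u)$. The function $m\prod_j\kappa_{s_j}$ is holomorphic in $\operatorname{Re}s\ge0$ and has modulus 1 on $i\mathbb R$. By (6) and the subharmonicity of the logarithm of its modulus, it has polynomial growth. By the Phragmén–Lindelöf principle it is an inner function.

Divide it by $\prod_{j\in\mathcal J}\kappa_{s_j'}$ to obtain another inner function $\Theta$. Then
$$n=g\cdot E\cdot\Theta,\qquad E=\prod_{j\in\mathcal J}\frac{\kappa_{s_j'}}{\kappa_{s_j}},\qquad g=e^{c_0s}b^{-1}\prod_{j\notin\mathcal J}\kappa_{s_j}^{-1}.$$
The function $g$ is tame, so (4) controls its contribution.

The intervals $[s_j,s_j']$ are disjoint, and $y\mapsto\arctan(t/y)$ has total variation at most $2\pi$ on $\mathbb R$. Hence
$$\Big|\int_0^t\operatorname{Re}\frac{E'}E(x+it')\,dt'\Big|\le4\pi .$$
After integration by parts, the contribution of $E$ is $O(\|\phi\|_*)$.

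Disjointness also gives $\big|\log|E(s_*)|\big|\le\log3$, and we have $|\kappa_{s_j}(s_*)|\ge1/3$. So (7) implies $-\log|\Theta(s_*)|\ll X$.

*Step 4: the inner factor.* Since $\Theta$ is meromorphic on $\mathbb C$, it is a unimodular constant times $e^{-\ell s}$, with $\ell\ge0$, times the Blaschke product over its zeros $u=u_1+iu_2$ with $u_1>0$. We have $-\log|\kappa_u(s_*)|\ge2s_*u_1/|s_*+\bar u|^2$, and therefore
$$\sum_{u_1<|x|}\frac{u_1}{1+u_2^2}\ll X.\tag{8}$$
With $p_y(t)=y/(y^2+t^2)$,
$$-\operatorname{Re}\frac{\Theta'}\Theta(x+it)=\ell+\sum_u\big(p_{u_1-x}+p_{u_1+x}\big)(t-u_2).$$
The term $\ell$ and the terms with $u_1\ge|x|$ are nonnegative. Each remaining term equals $\int_{|x|-u_1}^{|x|+u_1}\partial_yp_y(t-u_2)\,dy$.

For $y>0$, the kernel $\partial_yp_y$ is even, has integral zero, and is bounded by $t^{-2}$. Hence
$$\Big|\int\partial_yp_y(t-u_2)\phi(t)\,dt\Big|\le\int_0^\infty|\phi(u_2+t)+\phi(u_2-t)-2\phi(u_2)|\frac{dt}{t^2}\ll\frac{\|\phi\|_*}{1+u_2^2}.$$
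By (8), the remaining terms contribute $O(X\|\phi\|_*)$ in total. ∎

### 4.4. Proof of Proposition 6(b)

By [La], $\pi$ is a subquotient of the representation induced from $\sigma\otimes e^\mu$, where $\sigma$ is unitary cuspidal on a Levi subgroup $M_1\subset M$ and $\mu\in\mathfrak a_{M_1,\mathbb C}^*$. The representation $\sigma$ is relevant. Comparing infinitesimal characters gives $\Lambda(\sigma)+\|\mu\|\ll\Lambda$.

The Gindikin–Karpelevich formula gives
$$c_\alpha(\pi,s)=\prod_\beta c_\beta\big(\sigma,a_\beta s+\langle\mu,\beta^\vee\rangle\big).$$
Here $\beta$ runs over the reduced roots for $M_1$ that restrict to positive multiples of $\alpha$, and $0<a_\beta\asymp1$. The same identity holds for the functions $n$, up to a tame factor.

Apply (4) and Lemma 7. The changes of variable multiply $\|\phi\|_*$ by $O(\Lambda^4)$. This yields the decomposition, with the required bound for $\phi\in C_c^\infty(\mathbb R)$.

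Müller [Mü, Theorem 5.3] proved that the logarithmic derivative of Arthur's normalizing factor is tempered. Our factor differs from it by finitely many local factors that are rational and unimodular on $i\mathbb R$, so $\theta_\alpha$ is tempered. Testing against cutoffs of $(1+t^2)^{-k}$ shows that the nonnegative function $\theta_\alpha^+$ is tempered. Hence $\theta_\alpha^0$ is tempered too, and the bound extends to Schwartz functions. ∎

## 5. The upper bound

### 5.1. The trace formula

Let $J$ be Arthur's noninvariant distribution. We quote its two sides.

**Geometric side** ([FL18, Theorem 3.2]; see also [FLM15, §3]). There are $\delta_0>0$ and $k_0$ such that
$$J(h\otimes\mathbf 1_{K^S(\mathfrak n)})=\operatorname{vol}[G]\sum_{z\in Z_G(F)\cap K^S(\mathfrak n)}h(z)+O(N^{-\delta_0}\|h\|_{k_0}),\tag{9}$$
uniformly for $h$ with fixed compact support and fixed level at the finite places of $S$.

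**Spectral side** ([A82, Theorem 8.2], [FLM11, Corollary 1]). For $\tau\in W(M)$, let $L\supset M$ be the Levi subgroup for which $\mathfrak a_L$ is the fixed space of $\tau$. Choose $P\in\mathcal P(M)$ inside a member of $\mathcal P(L)$. Then $M(P,\tau)=M_{P|P}(\tau,\lambda)$ is unitary and independent of $\lambda\in i\mathfrak a_L^*$. Let $\mathcal M_L(P,\lambda)$ be the limit, attached to $L$, of the $(G,M)$-family $M_{Q|P}(\lambda)^{-1}M_{Q|P}(\lambda+\cdot)$. Then
$$J(f)=\sum_{M,\tau}c(M,\tau)\sum_\pi\int_{i(\mathfrak a_L^G)^*}\operatorname{tr}\big(\mathcal M_L(P,\lambda)M(P,\tau)I_\pi(P,\lambda,f)\big)\,d\lambda.\tag{10}$$
The constants $c(M,\tau)$ are positive, the expansion converges absolutely, and the term $M=G$ is $\operatorname{tr}\mathsf R_{\rm disc}(f)$. Only $\pi$ with $\tau\pi\cong\pi$ contribute.

Let $\Sigma_M^+$ contain one root from each pair $\pm\alpha$ of reduced roots. For $\alpha\in\Sigma_M^+$ use the factor $n_\alpha$ of §4, and put $n_{-\alpha}(\pi,s)=n_\alpha(\pi,-s)^{-1}$. For any $P,Q$, let $n_{Q|P}$ be the product of these factors over the roots of $P$ that are not roots of $Q$. The operators $R_{Q|P}=n_{Q|P}^{-1}M_{Q|P}$ satisfy the cocycle relation and are unitary for imaginary $\lambda$. They satisfy Proposition 6(a) for all adjacent pairs. Write $it_\alpha=\langle\lambda,\alpha^\vee\rangle$.

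We use three identities for $(G,M)$-families.

**(G1)** ([A88, Corollary 7.4].) Let $\nu$ and $\mathcal R$ be the families formed from $n_{Q|P}$ and $R_{Q|P}$. Then
$$\mathcal M_L=\sum d(L_1,L_2)\,\nu_L^{Q_1}\,\mathcal R_L^{Q_2}.$$
The sum is over $L_1,L_2\supset L$ with $\mathfrak a_L^{L_1}\oplus\mathfrak a_L^{L_2}=\mathfrak a_L^G$. The constants are positive, and the $Q_i$ are certain members of $\mathcal P(L_i)$.

**(G2)** ([A82, §7].) The scalar $\nu_L^{Q_1}$ is a linear combination, with fixed positive coefficients, of the products $\prod_{\alpha\in B}\theta_\alpha(\pi,t_\alpha)$. Here $B\subset\Sigma_M^+$ runs over the sets whose coroots project to a basis of $\mathfrak a_L^{L_1}$.

**(G3)** ([FL11], [FLM11, Theorem 4].) The operator $\mathcal R_L^{Q_2}$ is a fixed linear combination of products of normalized intertwining operators and of $\dim\mathfrak a_L^{L_2}$ first derivatives of rank one operators. The coroots of these rank one operators project to a basis of $\mathfrak a_L^{L_2}$.

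The identity in (G3) is formal. It needs only the cocycle relation and the fact that adjacent operators depend on one variable, so it applies to the $R_{Q|P}$.

### 5.2. The induction

Let $J^+(f)$ be the part of (10) obtained by keeping only $\tau=1$ and $(L_1,L_2)=(G,M)$, and replacing each $\theta_\alpha$ by $\theta_\alpha^+$. Thus
$$J^+(f)=\sum_{M,B}c'(M,B)\sum_\pi\int_{i(\mathfrak a_M^G)^*}\operatorname{tr}I_\pi(P,\lambda,f)\prod_{\alpha\in B}\theta_\alpha^+(\pi,t_\alpha)\,d\lambda .$$
Here $B\subset\Sigma_M^+$ runs over the bases of $(\mathfrak a_M^G)^*$, and $c'(M,B)>0$. The term $M=G$ is again $\operatorname{tr}\mathsf R_{\rm disc}(f)$. With the same range of summation, put
$$D_G(k)=\sum_{M,B}\sum_\pi\frac{\dim V_\pi}{\Lambda(\pi)^k}\prod_{\alpha\in B}\int\frac{\theta_\alpha^+(\pi,t)}{(1+|t|)^k}\,dt .$$
Define $D_{L'}(k)$ for a Levi subgroup $L'$ in the same way, with the same functions $\theta_\alpha^+$.

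**Proposition 8.** *Fix $\mathcal F$ and a compact set $\mathcal C\subset G(\mathbb A)^1$. For $k$ large enough, independent of $\mathfrak n$, the following hold.*

(i) *For every smooth bi-$K(\mathfrak n)$-invariant $f$ supported in $\mathcal C$, with left and right types in $\mathcal F$,*
$$|J(f)-J^+(f)|\ll N^{\dim G-1+\varepsilon}\|f\|_k .$$

(ii) *$D_G(k)\ll N^{\dim G+\varepsilon}$.*

*Proof.* We use induction on the semisimple $F$-rank, so we may assume (ii) for all proper Levi subgroups.

(i) For every $k$ and every multi-index $j$ there is $k'$ such that, for imaginary $\lambda$,
$$\|\partial_\lambda^jI_\pi(P,\lambda,f)\|\ll\|f\|_{k'}\,(\Lambda(\pi)+\|\lambda\|)^{-k}.\tag{11}$$
Indeed, $\|I_\pi(P,\lambda,f)\|\ll\|f\|_0$ for $\|\operatorname{Re}\lambda\|\le1$. Applying central elements of the enveloping algebra to $f$ gives the decay in this tube, and Cauchy's estimate gives the derivatives.

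Expand (10) by (G1) and (G2), and consider one term. Choose $P'\in\mathcal P(M)$ inside a member of $\mathcal P(L)$ that lies in $Q_2$. Conjugation by $R_{P'|P}(\lambda)$ replaces $P$ by $P'$ in $\mathcal R_L^{Q_2}$, in $M(P,\tau)$ and in $I_\pi$. This follows from the cocycle relation and the functional equation of the intertwining operators.

The operator $\mathcal R_L^{Q_2}(P',\lambda)$ involves only roots of $L_2$. So it depends only on the restriction $y$ of $\lambda$ to $\mathfrak a_L^{L_2}$, and we denote it by $\mathcal R(y)$. The variables $(t_\alpha)_{\alpha\in B}$ and $y$ are independent coordinates on $i(\mathfrak a_L^G)^*$. Up to a constant, our term is
$$\iint\prod_{\alpha\in B}\theta_\alpha(\pi,t_\alpha)\,\operatorname{tr}\big(\mathcal R(y)M(P',\tau)I_\pi(P',\lambda,f)\big)\,dt\,dy .$$
The trace is taken on $V_\pi$. Inside it, only $I_\pi$ depends on $t$. By (G3) and Proposition 6(a),
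$$\int\|\mathcal R(y)\|(1+\|y\|)^{-C}dy\ll X^C.$$

Substitute $\theta_\alpha=\theta_\alpha^++\theta_\alpha^0$, and let $B'\subset B$ be the set of roots at which $\theta_\alpha^+$ is chosen. All the integrals converge absolutely, by temperedness and (11). Apply Proposition 6(b) in each variable $t_\alpha$ with $\alpha\notin B'$. For any $k$, (11) then bounds the term by a constant times
$$(\log2N)^C\,\|f\|_{k'}\;\frac{\dim V_\pi}{\Lambda(\pi)^k}\prod_{\alpha\in B'}\int\frac{\theta_\alpha^+(\pi,t)}{(1+|t|)^k}\,dt,\tag{12}$$
with $k'$ depending on $k$.

The terms with $|B'|=\dim\mathfrak a_M^G$ are exactly those of $J^+(f)$. In every other term, $B'$ is a basis of $(\mathfrak a_M^{L'})^*$ for a *proper* Levi subgroup $L'\supset M$.

Let $L'U'$ be a parabolic subgroup with Levi factor $L'$, and let $V_\pi^{L'}$ be the analogue of $V_\pi$ for $L'$. Since $K(\mathfrak n)$ is normal in $K_{\rm fin}$, induction in stages, Frobenius reciprocity and (1) give
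$$\dim V_\pi\ll N^{\dim U'+\varepsilon}\dim V_\pi^{L'}.$$
So the sum of (12) over $\pi$ is $\ll N^{\dim U'+\varepsilon}D_{L'}(k)\|f\|_{k'}$. Apply the induction hypothesis and the inequality $\dim L'+\dim U'\le\dim G-1$. This proves (i), and also the convergence of $J^+(f)$.

(ii) For $T\ge2$, let $u_T\ge0$ be a smooth function on $G(F_\infty)^1$ with integral 1, supported in the ball of radius $c/T$, whose derivatives of order $k$ have $L^1$-norm $O(T^k)$. Let $e_{\mathcal F}$ be the idempotent of $\mathcal F$, and put
$$f_T=(e_{\mathcal F}*u_T*u_T^**e_{\mathcal F})\otimes\frac{\mathbf 1_{K(\mathfrak n)}}{\operatorname{vol}K(\mathfrak n)}.$$
All the traces in $J^+(f_T)$ are nonnegative.

Suppose that $\Lambda(\pi)+\|\lambda\|\le T$. The Casimir eigenvalue of $I_\pi(P,\lambda)$ is then $O(T^2)$, and the Casimir operator of $K_\infty$ is bounded on $V_\pi$. So each vector of a fixed basis of the Lie algebra acts on $V_\pi$ with norm $O(T)$. For small $c$ it follows that $\|I_\pi(P,\lambda,u_T^*)\varphi-\varphi\|\le\frac12\|\varphi\|$ on $V_\pi$, and hence
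$$\operatorname{tr}I_\pi(P,\lambda,f_T)\ge\tfrac14\dim V_\pi .$$

On the other hand, (i), (9), (1) and Sobolev's inequality give $J^+(f_T)\ll T^{k_1}N^{\dim G+\varepsilon}$ for some fixed $k_1$. The weight $\Lambda(\pi)^{-k}\prod_{\alpha\in B}(1+|t_\alpha|)^{-k}$ is $O((\Lambda(\pi)+\|\lambda\|)^{-k})$. Summing over dyadic $T$ proves (ii) for $k>k_1$. ∎

### 5.3. Proof of (B)

Choose $\mathcal F$ and an ideal $\mathfrak m$ supported in $S$ such that $h=u*u^*$ has types in $\mathcal F$ and level $\mathfrak m$. The function $f=|\mathcal G|\,h\otimes\mathbf 1_{K^S(\mathfrak n)}$ has level $\mathfrak m\mathfrak n$, support in a fixed compact set, and $\|f\|_k\ll_h1$.

Every term of $J^+(f)$ is nonnegative. By Proposition 8(i),
$$\operatorname{tr}\mathsf R_{\rm disc}(f)\le J^+(f)\le J(f)+O_h(N^{\dim G-1+\varepsilon}).$$
Divide by $|\mathcal G|\gg N^{\dim G-\varepsilon}$ and apply (9). For large $N$, only $z=1$ contributes there. This proves (B), and with (A) it proves Theorem 1. ∎
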